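\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage[leqno]{amsmath}
\usepackage{amsthm}

\newcommand\MW{{\rm MW}}
\newcommand\Pf{\operatorname{Pf}}
\newcommand\tr{\operatorname{tr}}
\newcommand\bR{{\mathbb R}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cH{{\mathcal H}}
\newcommand\cI{{\mathcal I}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\cR{{\mathcal R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp Spectral Asymptotics for Schr\"odinger operator with a strong magnetic field of variable rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
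\maketitle

\begin{abstract}
We consider the magnetic Schr\"odinger operator in any dimension $d$, with Planck parameter $h$ and coupling parameter $\mu$, when $\mu h$ is fixed or large. The field is either an arbitrary real analytic one or a generic smooth one. We prove the magnetic Weyl formula with the remainder $O(h^{1-d})$ at all energies outside a closed set of measure zero, no matter how the field degenerates. In particular, Demailly's Weyl law holds for these fields with the optimal remainder. For a general smooth field this estimate can fail at almost every positive energy.
\end{abstract}

\section{Introduction}

\subsection{Preface}

Let $B$ be a closed real $2$-form on a closed Riemannian manifold $(X,g)$ of dimension $d\ge2$. The subject of this paper is the operator
\begin{equation}
H=h^2\nabla^*\nabla+V=\sum_{j,k}\varrho^{-1}P_j\varrho g^{jk}P_k+V,\qquad P_j=hD_j-\mu A_j-h\Gamma_j,
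\label{1-1}
\end{equation}
acting on sections of $\cL\otimes E$, where $0<h\le1$, $\mu\ge0$ and $\varrho$ is the Riemannian density. The Hermitian line bundle $\cL$ has a connection with curvature $-i\mu h^{-1}B$, so that locally $dA=B$. The Hermitian bundle $E$, its unitary connection $\Gamma$ and its Hermitian endomorphism $V$ are fixed. All the data are smooth.

Let $e(x,\tau)$ be the trace of the Schwartz kernel of $1_{(-\infty,\tau]}(H)$ at $(x,x)$. Denote the non-zero eigenvalues of $B(x)$ by $\pm if_j$, $f_1\ge\dots\ge f_{r_x}>0$, and the eigenvalues of $V(x)$ by $V_i$. For the operator with $g,B,V$ frozen at $x$ and $\Gamma=0$, the function $e$ equals
\begin{equation}
\cE^\MW(x,\tau)=\frac{\varpi_q\,(\mu h)^{r_x}f_1\cdots f_{r_x}}{(2\pi)^{d-r_x}h^d}
\sum_{\alpha,i}\Bigl(\tau-\mu h\sum_j(2\alpha_j+1)f_j-V_i\Bigr)_+^{q/2}.
\label{1-2}
\end{equation}
Here $q=d-2r_x$, $\varpi_q$ is the volume of the unit ball in $\bR^q$, $\alpha_j=0,1,\dots$, and $t_+^0=1_{t\ge0}$. The problem is to estimate
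\begin{equation}
\cR=\Bigl|\int\bigl(e(x,\tau)-\cE^\MW(x,\tau)\bigr)\psi\,d{\rm vol}\Bigr|,\qquad\psi\in C^\infty(X).
\label{1-3}
\end{equation}

The magnetic Weyl formula goes back to Colin de Verdi\`ere \cite{CdV} and Demailly \cite{De}. For $\mu h=1$, $\psi=1$ and an arbitrary field, Demailly proved that $\cR=o(h^{-d})$ outside a countable set of energies. Sharp remainders are due to Ivrii. He treated fields of constant rank \cite{Iv1,Iv2} and several particular degenerations:
\begin{itemize}
\item $d=2$ and $|B|\asymp|x_1|^{\nu-1}$ \cite{Iv3,Iv4};
\item generic fields for $d=3$ \cite[\S5.2]{Iv3} and $d=4$ \cite{Iv5};
\item fields of non-full rank with one more pair of eigenvalues vanishing in codimension $3$ \cite{Iv2}.
\end{itemize}
See also the monograph \cite{Iv6}. As is pointed out in \cite{Iv2}, simple rescaling fails in higher dimensions, because the $f_j$ have different magnitudes.

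Among later works, Kordyukov \cite{Ko} obtained expansions for fixed smooth functions of $H$. Charles \cite{Ch} counted the eigenvalues between spectral gaps for non-degenerate $B$. Marinescu and Savale \cite{MS} found the leading term at the very bottom of the spectrum when $B$ vanishes on submanifolds. We know of no sharp remainder estimate for general degenerations.

\subsection{Assumptions}

\begin{definition}\label{def-1-1}
The field $B$ is \emph{of analytic type} if near each point there are smooth coordinates in which, for every $l$, the ideal $\cI_l\subset C^\infty$ generated by the coefficients of $B^l=B\wedge\dots\wedge B$ has finitely many real analytic generators.
\end{definition}

This is our only assumption. It obviously holds for all real analytic fields, for fields of constant rank, and for the fields of \cite{Iv3,Iv4}. It also holds for an open dense set of smooth fields in each cohomology class (Proposition \ref{prop-A-1}).

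\subsection{Results}

\begin{theorem}\label{thm-1-2}
Let $B$ be of analytic type and $\beta\in(0,\infty]$. There is a closed set $\cC_\beta\subset\bR$ of measure zero with the following property. For every compact $\mathcal K\subset\bR\setminus\cC_\beta$ and every $\psi\in C^\infty(X)$
\begin{equation}
\cR\le Ch^{1-d}
\label{1-4}
\end{equation}
uniformly for $\tau\in\mathcal K$, $h\in(0,1]$ and $\mu h$ in a neighbourhood of $\beta$.

If all the data are real analytic, then $\cC_\beta$ is countable. Each point of $\cC_\infty$ is an eigenvalue of $V$ at a zero of $B$.
\end{theorem}

The exceptional energies are critical values of Landau levels; see Definition \ref{def-2-2}. Now let $\cL$ be the $k$-th power of a fixed line bundle. Let $N_k(\tau)$ be the number of eigenvalues of $k^{-1}\nabla^*\nabla+V$ not exceeding $\tau$, and let $\cN(\tau)=h^d\int\cE^\MW d{\rm vol}$, calculated for $\mu h=1$.

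\begin{corollary}\label{cor-1-3}
Let $B$ be of analytic type. Then

(i) locally uniformly for $\tau\notin\cC_1$
\[
N_k(\tau)=k^{d/2}\cN(\tau)+O\bigl(k^{(d-1)/2}\bigr);
\]

(ii) if $V=0$, there are $c,C>0$ such that for all $k$
\[
|N_k(\tau)-k^{d/2}\cN(\tau)|\le C(k\tau)^{(d-1)/2},\qquad k^{-1}\le\tau\le c.
\]
\end{corollary}

Smoothness alone is not sufficient:

\begin{theorem}\label{thm-1-4}
On the round sphere $S^2$, with $V=0$, there is a smooth exact field such that for almost every $\tau>0$ and every $\theta<2/3$
\[
\limsup_{k\to\infty}\,k^{-\theta}|N_k(\tau)-k\cN(\tau)|=\infty.
\]
\end{theorem}

\begin{remark}\label{rem-1-5}
(i) The exponent in (\ref{1-4}) is optimal in the class of analytic fields, and the exceptional set cannot be omitted (Subsection \ref{sec-A-2}).

(ii) An extra potential $h^2V'$ changes nothing in the proofs. So, by the Lichnerowicz formula, Corollary \ref{cor-1-3}(i) covers Pauli operators and squares of Dirac operators.

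(iii) For the special even-dimensional fields of \cite{Iv3,Iv4,Iv5} Ivrii obtains smaller remainders, in general after adding correction terms. We do not recover these. Nor do we treat the potentials of magnitude $\mu h\to\infty$ which are allowed in \cite{Iv4}. For $\mu h\to0$ we prove (\ref{1-4}) only under a microhyperbolicity condition (Theorem \ref{thm-5-2}).
\end{remark}

\subsection{Plan}

In Section 2 we make all the $f_j$ comparable to monomials by a resolution of singularities. In Section 3 we attach to each point off the divisor a Darboux chart, with bounds independent of the ratios of the $f_j$. When the centre of the chart moves with unit speed in logarithmic coordinates, the operator in the chart varies monotonically at the given energy. So the integral (\ref{1-3}) becomes a spectral average, which we estimate in Section 4.

With round charts the summation in Section 5 would lose a factor $|\log h|$. We avoid this by using charts which are long in the directions where the field is weak. They exist because $dB=0$ forces these directions to be tangent to the hypersurfaces of degeneration.

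The division into zones, microhyperbolicity and the use of guiding centres follow Ivrii \cite{Iv3,Iv4,Iv6}. For spectral averaging see \cite{CHM}. The almost analytic deformation in Proposition \ref{prop-4-1} is adapted from Dimassi and Sj\"ostrand \cite[Chapter 12]{DS}, and the Tauberian argument is Pleijel's \cite{Pl}. Resolution of singularities was applied to another Weyl law by Ramacher \cite{Ra}.

\section{Geometry of the degeneration}

\subsection{Resolution}

We use Hironaka's theorem \cite{Hi} in the following form \cite[Theorem 1.10]{BM}. \emph{Let $\mathcal J\ne0$ be an ideal generated by finitely many real analytic functions on a connected open set. Over any relatively compact open subset there is a finite composition $\pi$ of blow-ups with smooth nowhere dense centres such that the product of $\pi^*\mathcal J$ and the Jacobian of $\pi$ is locally generated by a monomial. Its zero set, called the divisor, is a union of smooth hypersurfaces with normal crossings.} The map $\pi$ is proper, and it is a diffeomorphism outside closed null sets.

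Cover $X$ by finitely many patches as in Definition \ref{def-1-1}. In a given patch let $r$ be the largest index with $\cI_r\ne0$. Apply the theorem to the product of the analytic ideals generating $\cI_1,\dots,\cI_r$. In a local domain the factors of a non-zero principal ideal are principal, so each $\pi^*\cI_k$ is locally generated by a monomial.

Call a component of the divisor \emph{exceptional} if the Jacobian vanishes on it. Blow-ups with centres of codimension one are isomorphisms. Hence the restriction of $\pi$ to an exceptional component has rank at most $d-2$. By blowing up their pairwise intersections we make the non-exceptional components disjoint. We fix these resolutions, and we omit $\pi$ when composing functions with it.

Near a point $p$ of a resolution there are coordinates $(u,w)\in\bR^n\times\bR^{d-n}$, centred at $p$, in which the divisor is $\{u_1\cdots u_n=0\}$; possibly $n=0$. In Sections 2 and 3 \emph{smooth} means smooth in $(u,w)$ near $p$, and a \emph{unit} is a non-vanishing smooth function. We have
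\begin{equation}
\det d\pi=u^\rho\cdot\text{unit},\qquad B^k=u^{\nu_k}\Omega_k,\quad\Omega_k(p)\ne0\quad(k\le r),
\label{2-1}
\end{equation}
where $\Omega_k$ has smooth coefficients in the basis $dx$. At most one $\rho_i$ vanishes. If this happens we let it be $\rho_1$ and say that $p$ is \emph{of hypersurface type}. The germ $S_p=\{u=0\}$ is the \emph{stratum} through $p$.

By Cramer's rule the lift of $u^\rho\partial_j$, where $\partial_j=\partial_{x_j}$, is smooth. Up to a unit, its coefficient at $\partial_{u_i}$ is a minor of order $d-1$ formed from the derivatives of $\pi$ along $\{u_i=\text{const}\}$. Therefore
\begin{equation}
u^\rho\partial_j\ \text{ is smooth and tangent to every exceptional component.}
\label{2-2}
\end{equation}

\subsection{Adapted frame}

Let $\Pf_k$ be the Pfaffian of $(B_{ij})_{i,j\le2k}$, with $\Pf_0=1$. Put $F_k=\Pf_k/\Pf_{k-1}$ for $k\le r$ and $F_{r+1}=0$. Where $\Pf_k\ne0$, define for $j>2k$
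\begin{equation}
Z^k_j=\partial_j+\sum_{i\le2k}c^k_{ji}\partial_i\qquad\text{by}\qquad B(Z^k_j,\partial_i)=0\quad(i\le2k).
\label{2-3}
\end{equation}
Let $T_{2k-1}=Z^{k-1}_{2k-1}$, $T_{2k}=Z^{k-1}_{2k}$ for $k\le r$, and $T_j=Z^r_j$ for $j>2r$. The dual frame is denoted by $T^j$.

\begin{proposition}\label{prop-2-1}
After a linear change of $x$, the basis $\partial_j$ is orthonormal at $\pi(p)$ and the following holds near $p$.

(i) $F_k=u^{\sigma_k}\cdot\text{unit}$, where $0\le\sigma_1\le\dots\le\sigma_r$ componentwise. Further, $|F_k|\asymp f_k$ and $F_k(p)=f_k(p)$.

(ii) The $c^k_{ji}$ are smooth and vanish at $p$. The functions $B(Z^k_j,\partial_l)$ are smooth multiples of $F_{k+1}$, and $B=\sum_kF_k\,T^{2k-1}\wedge T^{2k}$.

(iii) If $p$ is of hypersurface type and $\sigma_{k,1}>0$, then $u^\rho Z^k_j$ is tangent to all the hypersurfaces $\{u_i=0\}$.
\end{proposition}

\begin{proof}
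Take a sequence of points off the divisor which tends to $p$. At each of them write $B=\sum f_k\,\omega^{2k-1}\wedge\omega^{2k}$ in an orthonormal coframe. Along a subsequence the coframes and the ratios $f_{k+1}/f_k$ converge. Let $dx_j$ be the limit coframe. The forms $B^k/(k!f_1\cdots f_k)$ converge to a multiple of $\Omega_k(p)$. The limit is a combination of products of the pairs $dx_{2l-1}\wedge dx_{2l}$, and the coefficient of $dx_1\wedge\dots\wedge dx_{2k}$ is $1$. Hence $\Pf_k=u^{\nu_k}\cdot\text{unit}$, and all coefficients of $B^k$ are smooth multiples of $\Pf_k$. Since $|B^k|\asymp f_1\cdots f_k$ and $f_{k+1}\le f_k\le C$, we get (i) with $\sigma_k=\nu_k-\nu_{k-1}$, $\nu_0=0$.

On a plane with coordinates $x_1,\dots,x_{2k},x_j$ the vector $Z^k_j$ spans the kernel of $B$. So on this plane
\begin{equation}
B^k/k!=\Pf_k\;\iota_{Z^k_j}(dx_1\wedge\dots\wedge dx_{2k}\wedge dx_j).
\label{2-4}
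\end{equation}
Thus $\pm c^k_{ji}\Pf_k$ is the coefficient of $B^k/k!$ with the index set $\{1,\dots,2k,j\}\setminus\{i\}$. This set is not a union of pairs, so $c^k_{ji}$ is smooth and vanishes at $p$. Next evaluate $B^{k+1}/(k+1)!$ on $\partial_1,\dots,\partial_{2k},Z^k_j,Z^k_l$. We find that $\Pf_kB(Z^k_j,\partial_l)$ is its coefficient with the indices $1,\dots,2k,j,l$. This gives the rest of (ii).

Finally, the form (\ref{2-4}) is closed. This means that
\[
u^\rho Z^k_j\log|\Pf_k|=-\sum_{i\le2k}u^\rho\partial_ic^k_{ji}.
\]
By (\ref{2-2}) the right side is smooth, and the left side equals $\nu_{k,1}u_1^{-1}u^\rho Z^k_ju_1$ plus a smooth function. As $\nu_{k,1}\ge\sigma_{k,1}>0$, (iii) follows.
\end{proof}

\subsection{Microhyperbolicity}

Let $m_0$ be the number of $k$ with $\sigma_k=0$. Then $B$ has rank $2m_0$ on $S_p$. For $\xi\in T_pS_p$ let $\dot f_k$ ($k\le m_0$) and $\dot V_i$ be the one-sided derivatives at $p$ along the ray $u=0$, $w=s\xi$, $s\ge0$. They exist by first order perturbation theory. Put
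\[
\cA_\beta=\{\beta,3\beta,5\beta,\dots\}^{m_0}\quad(0<\beta<\infty),\qquad\cA_0=[0,\infty)^{m_0},\qquad\cA_\infty=\emptyset.
\]
If $m_0=0$, each of these sets, including $\cA_\infty$, is understood to be one point.

\begin{definition}\label{def-2-2}
A pair $(\beta,\tau)\in[0,\infty]\times\bR$ is \emph{microhyperbolic at $p$} if there is $\xi\in T_pS_p$ such that for all $I\in\cA_\beta$ and all $i$
\begin{equation}
\sum_{k\le m_0}I_kf_k(p)+V_i(p)=\tau\quad\Longrightarrow\quad\sum_{k\le m_0}I_k\dot f_k+\dot V_i>0.
\label{2-5}
\end{equation}
\end{definition}

The intensities which vanish at $p$ do not enter this condition. For example, let $d=2$, $B=x_1^{\nu-1}dx_1\wedge dx_2$ and let $V$ be scalar. One can take $\pi={\rm id}$. On $\{x_1=0\}$ the condition says that $V\ne\tau$ or $\partial_{x_2}V\ne0$. This corresponds to the alternative (6.4), (6.5) of \cite{Iv4}.

\begin{proposition}\label{prop-2-3}
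Let $\beta\in(0,\infty]$. The set of $\tau$ such that $(\beta,\tau)$ fails to be microhyperbolic at some point has measure zero. For real analytic data and analytic patches it is countable.
\end{proposition}

\begin{proof}
It suffices to consider $\tau$ in a bounded interval and $p$ in a small piece $S$ of a stratum. If $m_0=0$, put $\mathbf h=V$. If $m_0>0$ and $\beta=\infty$, there is nothing to prove. In the remaining case the positive spectral subspaces of the Hermitian endomorphism $iB$ form a smooth bundle $\mathcal F$ over $S$. Let $\mathbf f$ be the restriction of $iB$ to $\mathcal F$, and let $\hat{\mathbf f}$ be its extension to symmetric powers as a derivation. Put
\[
\mathbf h=\beta(2\hat{\mathbf f}+\tr\mathbf f)\otimes1+1\otimes V\quad\text{on}\quad\bigoplus_{l\le l_0}{\rm Sym}^l\mathcal F\otimes E.
\]
For large $l_0$ the eigenvalues of $\mathbf h$ in our interval are exactly the numbers $\sum I_kf_k+V_i$, $I\in\cA_\beta$, which lie there. In a unitary trivialization $\mathbf h(w)$ is a smooth Hermitian matrix.

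Let $P$ be the projector onto $\ker(\mathbf h(p)-\tau)$. Condition (\ref{2-5}) means that $P(\partial_\xi\mathbf h)P$ is positive definite on the range of $P$. Suppose that this fails for all $\xi$. By the Hahn--Banach theorem there is a matrix $\mathbf D=P\mathbf DP\ge0$ with $\tr\mathbf D=1$ and $\tr(\mathbf D\,\partial_\xi\mathbf h)=0$ for all $\xi$. Then $(p,\mathbf D^{1/2})$ is a critical point of the function
\[
(w,\Psi)\mapsto\tr\bigl(\Psi^*\mathbf h(w)\Psi\bigr)\quad\text{on}\quad S\times\{\Psi:\tr\Psi^*\Psi=1\},
\]
and the critical value is $\tau$. Now apply Sard's theorem. A real analytic function has only finitely many critical values on each compact set.
\end{proof}

\section{Canonical form}

Until Theorem \ref{thm-5-2} we fix $p$ and a pair $(\beta_0,\tau_0)$ which is microhyperbolic at $p$. We estimate (\ref{1-3}) for a smooth function $\psi\ge0$ on the resolution, supported in $\{|(u,w)|\le\delta\}$ with small $\delta$. It is enough to consider one orthant, say $u_i>0$.

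\subsection{Zones}

Let $t=(\log u_1,\dots,\log u_n,w)$. Take a partition of unity formed by lattice translates in $t$ of one non-negative function supported in a cube of side $\delta$. The translated cubes $U$ which meet the support of $\psi$ are called \emph{cells}. In the definitions of the scales below, $u$ is taken at the centre $t^0$ of the cell. Constants never depend on the cell, $h$ or $\mu$.

Put $\gamma=u^\rho$. Let $\ell_0=\gamma u_1$ if $p$ is of hypersurface type, and $\ell_0=\gamma$ otherwise. Let $\omega$ be the product of the exceptional coordinates $u_i$. By (\ref{2-1})
\begin{equation}
\psi\,d{\rm vol}=\sum_U\omega\ell_0\,\psi_U(t)\,dt,
\label{3-1}
\end{equation}
where the $\psi_U\ge0$ are supported in $U$ and uniformly bounded with all derivatives. The effective coupling parameters are
\[
\mu_k=\mu\ell_0u^{\sigma_k}\quad(k\le r),\qquad\mu_{r+1}=0.
\]
They do not increase with $k$.

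The \emph{forbidden zone} consists of the cells with $\mu h\,u^{\sigma_1}\ge C_1$; it is empty if $r=0$. The constant $C_1$ is chosen in Proposition \ref{prop-4-3}, independently of $\delta$. If $\beta_0=\infty$ and $m_0>0$, we may assume that all cells are forbidden.

To every other cell we assign an index $m\ge m_0$ and two lengths $\ell\le L=M\ell\le\gamma$. For $p$ of hypersurface type, let $m_1$ be the number of $k$ with $\sigma_{k,1}=0$.
\begin{itemize}
\item[(a)] If $p$ is not of hypersurface type, then $m=r$ and $\ell=L=\gamma$.
\item[(b)] The \emph{outer zone} consists of the cells with $\mu_{m_1+1}\ge1$. Here $m>m_1$ is the largest index with $\mu_m\ge1$, $\ell=\ell_0$, and
\[
M=\max\bigl\{1,\ \min(\mu_m,\ \mu_{m+1}^{-1},\ u_1^{-1},\ \ell/h)\bigr\}.
\]
\item[(c)] The \emph{inner zone} consists of the cells with $\mu_{m_1+1}<1$. Here $m=m_1$ and $\ell=L=\gamma\bar u$. The number $\bar u$ is the largest value of $u_1$ in $(0,2\delta]$ for which $\mu_{m_1+1}\le1$, the other coordinates being fixed.
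\end{itemize}

We use the coordinates $\theta=t-t^0$, except that in case (c) the first one is replaced by $(u_1-u_1(t^0))/\bar u$. We work in $\{|\theta|\le c_0\}$, where $c_0$ is fixed and $\delta\ll c_0$. From now on a function or a vector field is called \emph{bounded} if it is uniformly bounded together with all its derivatives. By (\ref{2-2}) and Proposition \ref{prop-2-1}, smooth functions are bounded in the coordinates $\theta$, and so are
\begin{equation}
\ell\partial_j,\qquad LZ^m_j,\qquad L\partial_lc^m_{ji},\qquad\bigl(F_k/F_k(t^0)\bigr)^{\pm1}\ (k\le m),\qquad\mu LF_{m+1}.
\label{3-2}
\end{equation}
For $LZ^m_j$ in the outer zone this uses Proposition \ref{prop-2-1}(iii).

\subsection{Rescaling}

Write $z=(z',z'')\in\bR^{2m}\times\bR^{d-2m}$ and $y=(z'/\ell,z''/L)$.

\begin{proposition}\label{prop-3-1}
For $t\in U$ there are embeddings $x=\kappa_t(z)$ of $\{|y|\le c\}$ with $\kappa_t(0)=\pi(t)$ and $\partial_{z_j}\kappa_t(0)=T_j(t)$, such that $\kappa_t$ and $(\partial_z\kappa_t)^{\pm1}$ are bounded functions of $(t,y)$. Moreover,
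\begin{equation}
\mu\kappa_t^*B=\mu\sum_{k\le r}F_k(t)\,dz_{2k-1}\wedge dz_{2k}+d\sum_ja_j\,dz_j,
\label{3-3}
\end{equation}
where the $a_j(t,y)$ are bounded and $a_j=O(|y|^2)$.
\end{proposition}

\begin{proof}
Put
\[
Y_{2k-1}=T_{2k-1},\quad Y_{2k}=\frac{F_k(t)}{F_k}\,T_{2k}\quad(k\le m),\qquad Y_j=Z^m_j\quad(j>2m),
\]
and compose their flows:
\[
\kappa_t(z)=\exp(z_dY_d)\circ\dots\circ\exp(z_1Y_1)\,(\pi(t)).
\]
Let $\ell_j=\ell$ for $1\le j\le2m$ and $\ell_j=L$ for $j>2m$. By (\ref{3-2}) the fields $\ell_jY_j$ are bounded in the coordinates $\theta$. So the flows exist for $|y|\le c$, and their $\theta$-coordinates are bounded functions of $(t,y)$.

The Jacobi matrix of the flow of $\ell_jY_j$ in the coordinates $x$ solves a linear equation with the coefficient $\ell_j\partial_xY_j$. This coefficient is bounded by (\ref{3-2}). The vector $\partial_{z_j}\kappa_t$ is obtained by applying such matrices to $Y_j$, so it is bounded. Since $Y_j=\partial_j+O(\delta)$ at the centre, $\partial_z\kappa_t$ is close to the identity for small $c$ and $\delta$. Hence $\kappa_t$ is an embedding.

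Let $B_{(j)}$ be the restriction of $\kappa_t^*B$ to $\bR^j=\{z_{j+1}=\dots=z_d=0\}$, regarded as a form independent of the other variables. It is closed, and on $\bR^j$ the map $\kappa_t$ sends $\partial_{z_j}$ to $Y_j$. Therefore
\begin{equation}
B_{(j)}-B_{(j-1)}=d\int_0^{z_j}\kappa_t^*(\iota_{Y_j}B)\big|_{\bR^j}\,dz_j,
\label{3-4}
\end{equation}
where the $1$-form is integrated coefficientwise.

For $j\le2m$ the image of $\bR^j$ lies in the plane through $\pi(t)$ spanned by $\partial_1,\dots,\partial_j$. On this plane $\iota_{Y_j}B=0$ if $j=2k-1$, and $\iota_{Y_j}B=-F_k(t)\,dx_{2k-1}$ if $j=2k$. Also $\kappa_t^*dx_{2k-1}=dz_{2k-1}$ on $\bR^{2k}$. So
\[
B_{(2m)}=\sum_{k\le m}F_k(t)\,dz_{2k-1}\wedge dz_{2k}.
\]

For $j>2m$ the coefficients of $\iota_{Y_j}B$ are smooth multiples of $F_{m+1}$. Since $\mu LF_{m+1}$ is bounded, $\mu$ times the integral in (\ref{3-4}) has bounded coefficients. Sum over $j>2m$ and subtract from these coefficients their Taylor polynomials of degree one at $y=0$. This gives (\ref{3-3}) with some constant form as the first term. That form is the value of $\mu\kappa_t^*B$ at $z=0$.

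Finally, the $T_j$ with $j>2m$ are smooth linear combinations of the $Z^m_l$, with the unit matrix at $p$. A linear change of $z''$ therefore achieves $\partial_{z_j}\kappa_t(0)=T_j(t)$. Proposition \ref{prop-2-1}(ii) then identifies the constant form.
\end{proof}

\subsection{Model operator}

For a real skew-symmetric matrix $b$ let $\Pi_j=D_j-\frac12\sum_ib_{ij}z_i$, so that $[\Pi_j,\Pi_l]=ib_{jl}$. Let $\cH^l$, with the norm $\|\cdot\|_l$, be the Sobolev spaces on $\bR^d$ defined by $\Pi$ in place of $D$. Put
\[
\epsilon=h/\ell,\qquad\vartheta=h+\epsilon^2.
\]
We now measure $z$ in units of $h$, so that $y=\epsilon(z',z''/M)$.

\begin{proposition}\label{prop-3-2}
Let $\delta$, $c$ and $\epsilon_0$ be small, let $\mu h$ be close to $\beta_0$, and let $U$ be a cell outside the forbidden zone with $\epsilon\le\epsilon_0$. There are linear coordinates $(s,t^\perp)$ on $U$ and charts centred at $\pi(t)$, $t\in U$, in which $H$ on $\{|y|\le c\}$ is unitarily equivalent to
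\begin{equation}
H_s=\sum_{j,k}(\Pi_j-a_j)G^{jk}(\Pi_k-a_k)+W+\vartheta H'.
\label{3-5}
\end{equation}
Uniformly in the parameter $t^\perp$ the following holds.

(i) The matrix $b=b'\oplus b''$ is independent of $s$, and $|b|\le C$. Further, $M\le\epsilon^{-1}$. If $M>1$, then $\epsilon|b'^{-1}|\le C/M$.

(ii) $H'$ is symmetric and of first order in $\Pi$. All coefficients are bounded functions of $(s,y)$, defined for $y\in\bR^d$. The matrix $G$ is uniformly positive, and $a=O(|y|^2)$. For $\epsilon=\vartheta=0$, (\ref{3-5}) is the operator frozen at $\pi(t)$.

(iii) With some $c'>0$,
\begin{equation}
\langle(\partial_sH_s)v,v\rangle+C\|(H_s-\tau_0)v\|^2\ge c'\|v\|_2^2,\qquad v\in\cH^2.
\label{3-6}
\end{equation}
This remains true if $\epsilon$ and $\vartheta$ are replaced by smaller non-negative numbers, with $M$ and the coefficient functions fixed.
\end{proposition}

\begin{proof}
\emph{Reduction.} Take $\xi$ from Definition \ref{def-2-2}. If $n=0$ we may assume that $\xi\ne0$. Write
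\[
t=t^0+s\,(K,\dots,K,\xi)+t^\perp,
\]
where $K\ge1$ will be chosen later and $t^\perp$ is orthogonal to $(K,\dots,K,\xi)$. Let $F^0_k=f_k(p)$ for $k\le m_0$ and $F^0_k=F_k(t^0)$ for $m_0<k\le r$. Let $b^0$ be the matrix of $\sum F^0_k\,dz_{2k-1}\wedge dz_{2k}$, and $b_*$ its upper left block of size $2m_0$. Put
\begin{gather*}
\lambda_{2k-1}=\lambda_{2k}=\bigl(F_k(t)/F_k^0\bigr)^{1/2}\quad(k\le r),\qquad\lambda_j=e^{Ks/2}\quad(j>2r),\\
\Lambda_t={\rm diag}(\lambda_j^{-1})\,(e^{sQ}O\oplus1).
\end{gather*}
Here $e^{sQ}$ and the orthogonal matrix $O$ preserve the form $b_*$; they are chosen below.

We use the chart $\kappa_t(h\Lambda_tz)$. Since $m\ge m_0$, the matrix $\Lambda_t$ respects the splitting $(z',z'')$, and the bounds of Proposition \ref{prop-3-1} persist. The constant part of the field becomes $b=\mu hb^0$, which does not depend on $t$. Outside the forbidden zone $|b|\le C$. In the outer zone $\epsilon|b'^{-1}|\le C/\mu_m$. This proves (i).

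Choose the gauge of $\cL$ according to (\ref{3-3}). Trivialize $E$ by a fixed unitary frame multiplied by a unitary matrix $e^{sQ_1}O_1$. Conjugate by the square root of the density, which adds $\epsilon^2$ times a bounded potential. This term and the terms containing $h\Gamma_j$ form $\vartheta H'$. To extend the coefficients to $\bR^d$, replace $y$ in them by $\chi_0(y/c)y$, where $\chi_0\in C_0^\infty$ equals $1$ on the unit ball. This proves (ii).

\emph{The derivative at the centre.} We have $G(s,0)=\Lambda_t^{-1}\hat G\,(\Lambda_t^{-1})^T$, where $\hat G$ is the dual metric in the frame $T_j$. It is smooth, and $\hat G(p)=1$. The fields $u_i\partial_{u_i}$ vanish at $p$. So, as $\delta\to0$, uniformly in the cells,
\[
G(s,0)\to1,\quad\partial_sG(s,0)\to\dot G,\qquad W(s,0)\to W_0,\quad\partial_sW(s,0)\to\dot W.
\]
The limits depend on $K$ only through diagonal terms of $\dot G$. These are $K|\sigma_k|$ in the places $2k-1,2k$, and $K$ in the places $j>2r$. Note that $|\sigma_k|\ge1$ for $k>m_0$.

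For symmetric $\mathsf S$ one can take $Q=b_*^{-1}\mathsf S$. For $O=1$ this subtracts $Q+Q^T=[b_*^{-1},\mathsf S]$ from the upper left block $\dot G_*$ of $\dot G$. The map $\mathsf S\mapsto[b_*^{-1},\mathsf S]$ is skew-adjoint on symmetric matrices, so its range complements its kernel. Hence we can choose $Q$ so that $\dot G_*$ commutes with $b_*$. Then we choose $O$ so that $\dot G_*={\rm diag}(g_1,g_1,\dots,g_{m_0},g_{m_0})$.

The upper left block $G_*$ of $G(s,0)$ is also defined on the ray $u=0$, $w=s\xi$. There $\pm if_k$ are the eigenvalues of $G_*^{1/2}b_*G_*^{1/2}$. So $g_k=\dot f_k/f_k$, after renumbering equal intensities. In the same way we choose $Q_1,O_1$ so that $W_0={\rm diag}(V_i)$ and $\dot W={\rm diag}(\dot V_i)$. Here and below $f_k,V_i$ are taken at $p$. For every $\varepsilon>0$ we obtain
\begin{equation}
\dot G\ge(\dot G_*-\varepsilon)\oplus(K-C_\varepsilon),
\label{3-7}
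\end{equation}
with $C_\varepsilon$ independent of $K$.

\emph{Positivity.} Let $H^*=\sum\Pi_j^2+W_0$ and $\dot H^*=\sum\Pi_j\dot G^{jk}\Pi_k+\dot W$. The operators $\Pi_{2k-1}^2+\Pi_{2k}^2$ ($k\le m_0$) and $\sum_{j>2m_0}\Pi_j^2$ act in different variables. The points of their joint spectrum have the form $(I_kf_k)_k$, $I_0$, with $I\in\cA_{\mu h}$ and $I_0\ge0$. Put $\Xi=\sum_{k\ge1}I_kf_k+V_i-\tau_0$. We claim that for suitable $\varepsilon,K,C$ and some $c_2>0$
\begin{equation}
\sum_{k\ge1}I_k(\dot f_k-\varepsilon f_k)+\dot V_i+(K-C_\varepsilon)I_0+C(\Xi+I_0)^2\ge c_2.
\label{3-8}
\end{equation}
By (\ref{2-5}) and compactness there is $c_2$ such that $\sum I_k\dot f_k+\dot V_i\ge2c_2$ whenever $|\Xi|\le2c_2$ and $\mu h$ is close to $\beta_0$. In the region $|\Xi+I_0|\le c_2$ the vector $I$ stays in a compact set. There (\ref{3-8}) holds for $I_0\le c_2$ if $\varepsilon$ is small and $K\ge C_\varepsilon$. It holds for $I_0\ge c_2$ if $K$ is large enough. Outside this region it holds for large $C$, since $|I|\le C'(1+|\Xi+I_0|)$.

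By (\ref{3-7}), (\ref{3-8}) and the elliptic estimate $\|v\|_2\le C(\|H^*v\|+\|v\|)$, inequality (\ref{3-6}) holds for the pair $H^*,\dot H^*$. The norms of $H_s-H^*$ and $\partial_sH_s-\dot H^*$ from $\cH^2$ to $L^2$ tend to zero with $\delta+c+\epsilon_0$. This proves (iii).
\end{proof}

\section{Estimates}

\subsection{Estimates. I. Model operator}

Fix a cell as in Proposition \ref{prop-3-2} and fix $t^\perp$. Let $\varphi(s)\ge0$ be a bounded function supported in the cell. Choose a large $C_0$, so that $V$ and $H_s$ are not less than $1-C_0$ and $\tau_0>2-C_0$. Let $\delta_0$ be the Dirac mass at $z=0$ times a unit vector of the fibre, and put
\[
\phi=(H_s+C_0)^{-d-1}\delta_0,\qquad R_s=(H_s-\zeta)^{-1},\qquad\Phi(\zeta)=\int\langle R_s\phi,\phi\rangle\varphi\,ds.
\]
Denote by $\Phi_0$ the same function for $\epsilon=\vartheta=0$.

On each unit ball $H_s$ is gauge equivalent to a uniformly elliptic operator with bounded coefficients. So $(H_s+C_0)^{-1}:\cH^l\to\cH^{l+2}$ is uniformly bounded for every $l\in\mathbb Z$. Commutation with $z_j$ lowers the order by one, $z_j\delta_0=0$, and $\delta_0\in\cH^{-d}$. Hence
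\begin{equation}
\|z^\alpha\partial_s^j\phi\|_{2+|\alpha|}\le C_{\alpha j},\qquad\|z^\alpha\partial_s^j\partial_\epsilon^k\partial_\vartheta^l\phi\|_2\le C_{\alpha jkl}.
\label{4-1}
\end{equation}
For the second bound note that the coefficients of $\partial_\epsilon^kH_s$ grow at most like $|z|^k$.

Let $\cD$ consist of the rectangle $|{\rm Re}\,\zeta-\tau_0|\le c_1$, $0<{\rm Im}\,\zeta\le c_1$, and of the broken line with vertices $\tau_0-c_1+ic_1$, $-C_0+ic_1$, $-C_0$. Here $c_1$ is a small constant. Put $\eta={\rm Im}\,\zeta$ in the rectangle and $\eta=c_1$ on the broken line.

\begin{proposition}\label{prop-4-1}
Let $\zeta\in\cD$, and let $v(s)$ be a bounded function with values in $L^2$. Then
\begin{gather}
\Bigl|\int\langle R_sv,v\rangle\varphi\,ds\Bigr|\le C,\qquad\int\|R_sv\|_2^2\,\varphi\,ds\le C\eta^{-1},\label{4-2}\\
|\Phi(\zeta)-\Phi_0(\zeta)|\le C(\epsilon^2+\vartheta).\label{4-3}
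\end{gather}
\end{proposition}

\begin{proof}
For a function $\mathsf T(s)$ let $\tilde{\mathsf T}=\sum_{j\le N}(-i\varsigma)^j\partial_s^j\mathsf T/j!$, where $N$ is large and fixed. Then $(\partial_\varsigma+i\partial_s)\tilde{\mathsf T}=O(\varsigma^N)$.

Let $\zeta$ lie in the rectangle, let $0\le\varsigma\le c_1$, and let $v_1=(\tilde H-\zeta)v_0$. We have
\begin{gather*}
-{\rm Im}\langle v_1,v_0\rangle\ge\varsigma\langle(\partial_sH_s)v_0,v_0\rangle+\eta\|v_0\|^2-C\varsigma^2\|v_0\|_2^2,\\
\|(H_s-\tau_0)v_0\|\le\|v_1\|+Cc_1\|v_0\|_2.
\end{gather*}
For small $c_1$, (\ref{3-6}) gives
\[
\|v_1\|\,\|v_0\|+C\varsigma\|v_1\|^2\ge\tfrac12c'\varsigma\|v_0\|_2^2+\eta\|v_0\|^2.
\]
Together with ellipticity this yields $\|v_0\|_2\le C(\varsigma+\eta)^{-1}\|v_1\|$. By continuity in $\varsigma$ the operator $\tilde H-\zeta:\cH^2\to L^2$ is invertible. Commuting it with the weights, we get by induction on $l$
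\begin{equation}
\|\langle z\rangle^l(\tilde H-\zeta)^{-1}\langle z\rangle^{-l}\|_{L^2\to\cH^2}\le C_l(\varsigma+\eta)^{-l-1}.
\label{4-4}
\end{equation}

The first integral in (\ref{4-2}), as well as $\partial_\epsilon^2\Phi$ and $\partial_\vartheta\Phi$, is a finite sum of integrals of functions
\[
J(s)=\varphi\,\langle R_s\mathsf A_1R_s\cdots\mathsf A_jR_sv,v'\rangle,\qquad0\le j\le2.
\]
Here the $\mathsf A_i$ are derivatives of $H_s$ in $\epsilon$ or $\vartheta$. If $j>0$, then $v$ is $\phi$ or one of its derivatives, and it satisfies (\ref{4-1}).

Define $J(s,\varsigma)$ by replacing $\varphi,H_s,\mathsf A_i,v$ by their extensions at $\varsigma$, and $v'$ by its extension at $-\varsigma$. By (\ref{4-4}),
\[
|J|\le C\varsigma^{-N_0},\qquad|(\partial_\varsigma+i\partial_s)J|\le C\varsigma^{N-N_0},
\]
where $N_0$ is independent of $N$. Take $N\ge N_0$ and $\chi_1\in C_0^\infty(-c_1,c_1)$ equal to $1$ near $0$. Then
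\[
\int J(s)\,ds=-\iint_{\varsigma>0}(\partial_\varsigma+i\partial_s)\bigl(\chi_1(\varsigma)J\bigr)\,d\varsigma\,ds=O(1).
\]
On the broken line $J=O(1)$ without any deformation.

This proves the first bound in (\ref{4-2}). The second follows from ellipticity and from ${\rm Im}\,\zeta\,\|R_sv\|^2={\rm Im}\langle R_sv,v\rangle$; on the broken line it is trivial.

By Proposition \ref{prop-3-2}(iii), the bounds for $\partial_\epsilon^2\Phi$ and $\partial_\vartheta\Phi$ hold for all smaller values of $\epsilon$ and $\vartheta$. So (\ref{4-3}) follows once $\partial_\epsilon\Phi=0$ at $\epsilon=\vartheta=0$. At this point $H_s$ and $\delta_0$ are even under $z\mapsto-z$, while $\partial_\epsilon H_s$ is odd, since $a=O(|y|^2)$. Each term of $\partial_\epsilon\Phi$ contains exactly one odd factor and therefore vanishes.
\end{proof}

\subsection{Estimates. II. Original operator}

Transfer $\delta_0$ to $X$ by the unitary equivalence of Proposition \ref{prop-3-2}. Define $\phi_H$ and $\Phi_H$ in the same way as $\phi$ and $\Phi$, with $H$ in place of $H_s$. Put
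\[
\eta_*=\epsilon M^{-1/2}=h(\ell L)^{-1/2}.
\]
Decreasing $\epsilon_0$, we may assume that $\eta_*\le c_1$.

\begin{proposition}\label{prop-4-2}
If $\zeta\in\cD$ and $\eta\ge\eta_*$, then $|\Phi_H(\zeta)-\Phi(\zeta)|\le C\eta_*^2\eta^{-2}$.
\end{proposition}

\begin{proof}
Let $\chi(y)$ be a real cut-off function supported in $\{|y|<c\}$ and equal to $1$ for $|y|\le c/2$. Then
\[
(H+C_0)^{d+1}(\chi\phi-\phi_H)=[(H_s+C_0)^{d+1},\chi]\phi.
\]
On the support of $1-\chi$ we have $|z|\ge c/(2\epsilon)$. So by (\ref{4-1}) both $\phi_H-\chi\phi$ and $(1-\chi^2)\phi$ are $O(\epsilon^3)$ in $L^2$. The errors which they cause below are $O(\epsilon^3/\eta)$. This is admissible, because $\epsilon^3\le\eta_*^2$.

Put $v_+=R_s\phi$, $v_-=R_s^*\phi$ and $q_\pm=[H_s,\chi]v_\pm$. Then $(H-\zeta)\chi v_+=\chi\phi+q_+$, and similarly for $v_-$ with $\bar\zeta$. These two identities give
\[
\langle(H-\zeta)^{-1}\chi\phi,\chi\phi\rangle=\langle R_s\phi,\chi^2\phi\rangle-\langle q_+,\chi v_-\rangle+\langle(H-\zeta)^{-1}q_+,q_-\rangle.
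\]
The operator $[H_s,\chi]$ is of first order, has coefficients $O(\epsilon)$, and is supported where $|y|\ge c/2$. Therefore
\begin{equation}
|\Phi_H-\Phi|\le C\frac{\epsilon^3}\eta+C\epsilon\Bigl(1+\frac\epsilon\eta\Bigr)\mathsf m,\qquad\mathsf m=\sum_{j,\pm}\int\|y_jv_\pm\|_1^2\,\varphi\,ds.
\label{4-5}
\end{equation}

We estimate $\mathsf m$ in two ways. It is enough to consider $v_+$, since (\ref{4-2}) also holds for $R_s^*$. First, $y_jv_+=R_sy_j\phi+R_s[H_s,y_j]v_+$. So (\ref{4-1}) and (\ref{4-2}) give $\mathsf m\le C\eta^{-1}(\epsilon/\eta)^2$.

Second, if $M>1$, we use the guiding centre
\[
\hat y'=y'-\epsilon b'^{-1}\Pi',\qquad\hat y''=y''=\epsilon z''/M.
\]
These operators do not depend on $s$, and $\hat y'$ commutes with all the $\Pi_l$. By Proposition \ref{prop-3-2}(i), $[H_s,\hat y_j]$ has norm $O(\epsilon/M)$ from $\cH^2$ to $L^2$. Also $M\hat y_j\phi$ is a bounded function of $s$, and $\|(y_j-\hat y_j)v_+\|_1\le CM^{-1}\|v_+\|_2$. The same identity with $\hat y_j$ in place of $y_j$ now gives $\mathsf m\le C\eta^{-1}M^{-2}(1+\epsilon/\eta)^2$. For $M=1$ this follows from the first bound.

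Let $\varkappa=\epsilon/\eta\le M^{1/2}$. The last term of (\ref{4-5}) does not exceed
\[
C\varkappa(1+\varkappa)\min\bigl(\varkappa,(1+\varkappa)/M\bigr)^2\le C'\varkappa^2/M,
\]
as one sees separately for $\varkappa\le1$ and for $1\le\varkappa\le M^{1/2}$. Since $\varkappa^2/M=\eta_*^2/\eta^2$, the proof is complete.
\end{proof}

\subsection{Estimates. III. Forbidden zone}

\begin{proposition}\label{prop-4-3}
Let $\tau\le\tau_0+\frac12$. Then $e$ and $\cE^\MW$ do not exceed $Ch^{-d}$ for all $x$ and $\mu$. If $C_1$ is large, then in the forbidden zone $\cE^\MW=0$ and $e\le Ch^{-d}(h/\ell_0)^2$.
\end{proposition}

\begin{proof}
By the diamagnetic inequality \cite{HSU}, the heat kernel of $H+C_0-1$ is dominated by the heat kernel of the scalar operator $-h^2\Delta$. Hence
\begin{equation}
\tr(H+C_0)^{-d}(x,x)\le Ch^{-d}.
\label{4-6}
\end{equation}
The same is true for the Dirichlet restrictions of $H$ and for the frozen operators. This gives the first statement.

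Let $x$ be the image of a point of a forbidden cell. The fields $\ell_0\partial_j$ are bounded in the coordinates $t$. So on the ball $\mathcal B$ of radius $c\ell_0$ about $x$ the function $B_{12}=F_1$ has constant sign, and $|F_1|\asymp u^{\sigma_1}$. Since $[P_1,P_2]=i\mu hB_{12}+O(h^2)$, the Dirichlet restriction satisfies $H_{\mathcal B}\ge\tau_0+2$ for large $C_1$. Also $\cE^\MW=0$, because $\mu hf_1$ is large.

We may assume that $\ell_0/h$ is large. Let $\Theta\ge0$ be an even Schwartz function with $\int\Theta=2$ and with $\hat\Theta$ supported in $[-1,1]$. Let $T$ be a small multiple of $\ell_0/h$. Let $\Upsilon$ be the convolution of $T\Theta(T\,\cdot)$ with the indicator function of $\{\lambda^2\le\tau_0+C_0+1\}$. Then $\Upsilon\ge1$ for $\lambda^2\le\tau+C_0$, and $\Upsilon\le CT^{-2}\lambda^{-2d}$ for $\lambda^2\ge\tau_0+C_0+2$. By the finite propagation speed for the wave equation and (\ref{4-6}),
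\[
e(x,\tau)\le\tr\Upsilon\bigl(\sqrt{H+C_0}\bigr)(x,x)=\tr\Upsilon\bigl(\sqrt{H_{\mathcal B}+C_0}\bigr)(x,x)\le CT^{-2}h^{-d}.\qedhere
\]
\end{proof}

\section{Calculations}

\subsection{Calculations. I. One cell}

\begin{proposition}\label{prop-5-1}
For every cell outside the forbidden zone and $|\tau-\tau_0|\le c_1$
\begin{equation}
\Bigl|\int(e-\cE^\MW)(\pi(t),\tau)\,\psi_U(t)\,dt\Bigr|\le Ch^{-d}\min\bigl(1,h(\ell L)^{-1/2}\bigr).
\label{5-1}
\end{equation}
\end{proposition}

\begin{proof}
If $\epsilon>\epsilon_0$, then $M\le\epsilon_0^{-1}$ and Proposition \ref{prop-4-3} suffices. Let $\epsilon\le\epsilon_0$.

The functions $\Phi_H$ and $\Phi_0$ have the form $\int(\lambda-\zeta)^{-1}d\mathsf n(\lambda)$, with positive measures $\mathsf n_H$, $\mathsf n_0$ on $[1-C_0,\infty)$ of mass $O(1)$. Put $\mathsf p(\zeta)=(\zeta+C_0)^{2d+2}$. Let $\mathcal G$ be the contour which goes from $-C_0$ through $-C_0+ic_1$ and $\tau+ic_1$ to $\tau+i\eta_*$, preceded by its mirror image coming from $\tau-i\eta_*$. Closing it by a segment, we find for real $\lambda\ge1-C_0$, $\lambda\ne\tau$,
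\[
\frac1{2\pi i}\int_{\mathcal G}\frac{\mathsf p(\zeta)\,d\zeta}{\lambda-\zeta}=\mathsf p(\lambda)1_{\lambda\le\tau}+\frac{\mathsf p(\tau)}\pi\arctan\frac{\eta_*}{\lambda-\tau}+O(\eta_*).
\]
At $\lambda=\tau$ the left side is $O(1)$ by continuity. Note that $\arctan(1/\varkappa)=(\varkappa+O(1))/(1+\varkappa^2)$ for real $\varkappa\ne0$. Integration in $\lambda$ therefore gives Pleijel's inequality
\[
\Bigl|\int_{\lambda\le\tau}\mathsf p\,d\mathsf n_H-\frac1{2\pi i}\int_{\mathcal G}\mathsf p\,\Phi_H\,d\zeta\Bigr|\le C\eta_*\bigl(1+|\Phi_H(\tau+i\eta_*)|\bigr),
\]
and the same for $\mathsf n_0$, $\Phi_0$. By Propositions \ref{prop-4-1} and \ref{prop-4-2} both right sides are $O(\eta_*)$, and
\[
\int_{\mathcal G}|\Phi_H-\Phi_0|\,|d\zeta|\le C(\eta_*+\epsilon^2+h)\le C'\eta_*.
\]
In the last step we used $M\le\epsilon^{-1}$ and $\ell L\le1$. Thus $\int_{\lambda\le\tau}\mathsf p\,d(\mathsf n_H-\mathsf n_0)=O(\eta_*)$.

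Take $\varphi=\psi_U\,(\det G(s,0))^{1/2}$ and sum over an orthonormal basis of the fibre. In the chart $d{\rm vol}=h^d(\det G)^{-1/2}dz$. So the last integral becomes $h^d\int(e-\cE^\MW)\psi_U\,ds$. It remains to integrate over $t^\perp$.
\end{proof}

\subsection{Calculations. II. Summation}

We arrive at the local form of the main result. It includes the case $\mu h\to0$.

\begin{theorem}\label{thm-5-2}
Let $B$ be of analytic type, and let $(\beta_0,\tau_0)\in[0,\infty]\times\bR$ be microhyperbolic at $p$. Then there are neighbourhoods of $p$ and of $(\beta_0,\tau_0)$ such that $\cR\le Ch^{1-d}$ for every smooth $\psi$ supported in the former, uniformly for $(\mu h,\tau)$ in the latter and $h\in(0,1]$.
\end{theorem}

\begin{proof}
Any real $\psi$ is a difference of two non-negative ones, so let $\psi\ge0$. Write $[\varkappa]=\min(\varkappa,\varkappa^{-1})^{1/2}$. By (\ref{3-1}) and Propositions \ref{prop-4-3} and \ref{prop-5-1}, the contribution of a cell does not exceed $Ch^{1-d}\omega\,\mathsf r_U$, where
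\[
\mathsf r_U=\begin{cases}
[\ell_0/h]&\text{in the forbidden zone},\\
1&\text{in case (a)},\\
[\ell_0/h]+u_1^{1/2}+\sum_{k\le r}[\mu_k]&\text{in the outer zone},\\
u_1/\bar u&\text{in the inner zone}.
\end{cases}
\]
In the outer zone we have estimated $\min(\ell_0/h,M^{-1/2})$ using $\mu_{m+1}<1\le\mu_m$.

Fix the exceptional coordinates of the centre. If $p$ is not of hypersurface type, only $O(1)$ cells remain. Otherwise $u_1$ runs through a geometric progression, with $O(1)$ cells for each term. The quantities $\ell_0/h$ and $\mu_k$ are constant multiples of positive powers of $u_1$. In the inner zone $\bar u$ is constant and $u_1\le\bar u$. So in both cases $\sum\mathsf r_U\le C$.

Finally, each exceptional coordinate runs through a geometric progression bounded from above. So the sum of $\omega$ over their values is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1-2}]
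Let $\bR\setminus\cC_\beta$ be the set of $\tau_0$ such that (\ref{1-4}) holds for every $\psi$, uniformly for $(\mu h,\tau)$ in a neighbourhood of $(\beta,\tau_0)$ independent of $\psi$. This set is open.

Suppose that $(\beta,\tau_0)$ is microhyperbolic at all points of all the resolutions. Split $\psi$ into functions compactly supported in the patches and lift them by $\pi$. The lifts have compact supports. So a finite partition of unity and Theorem \ref{thm-5-2} show that $\tau_0\notin\cC_\beta$. Now apply Proposition \ref{prop-2-3}. For $\beta=\infty$ condition (\ref{2-5}) is void unless $B(\pi(p))=0$ and $\tau_0$ is an eigenvalue of $V(\pi(p))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-1-3}]
Take $\psi=1$ and $\mu=kh$. For (i) let $h=k^{-1/2}$. For (ii) let $h=(k\tau)^{-1/2}$, so that $\mu h=\tau^{-1}$, and apply Theorem \ref{thm-1-2} with $\beta=\infty$ at the energy $1\notin\cC_\infty$. By the homogeneity of (\ref{1-2}) the principal part equals $k^{d/2}\cN(\tau)$.
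\end{proof}

\appendix
\section{Appendix: Examples}

\subsection{Generic fields}

The transversality used here goes back to Martinet \cite{Ma}.

\begin{proposition}\label{prop-A-1}
In each cohomology class the closed forms which are transversal to all the submanifolds $\{\text{\rm rank}=2m\}\subset\Lambda^2T^*X$ form an open dense set. They are of analytic type.
\end{proposition}

\begin{proof}
Choose finitely many exact forms $d\alpha_j$ which span every fibre of $\Lambda^2T^*X$. By the parametric transversality theorem, $B+\sum c_j\,d\alpha_j$ is transversal for almost all $(c_j)$. This gives the density.

Near a point of rank $2m$ we may assume that $\Pf_m\ne0$. Let $B^\sharp=(B(Z^m_j,Z^m_l))_{j,l>2m}$. Then ${\rm rank}\,B=2m+{\rm rank}\,B^\sharp$. Transversality at this point means that the entries of $B^\sharp$ above the diagonal have independent differentials. This property is stable, and it implies transversality at all nearby points. So our set is open.

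Further, $\cI_k=(1)$ for $k\le m$, and $\cI_{m+k}$ is generated by the Pfaffians of order $2k$ of $B^\sharp$. If the entries of $B^\sharp$ are taken as some of the coordinates, these generators are polynomials.
\end{proof}

\subsection{Sharpness}\label{sec-A-2}

Let $X=\mathbb T^2\times S^{d-2}$, $d\ge3$, and $V=0$. Let $B$ be a constant field on the flat torus, with intensity $f$ and flux $2\pi$. For $f<\tau<3f$, $N_k(\tau)$ equals $k$ times the counting function of the sphere at $\lambda=k(\tau-f)$. The latter has jumps of magnitude $\lambda^{(d-3)/2}$. Its Weyl term changes only by $O(\lambda^{(d-4)/2})$ when $k$ increases by $1$. So the remainder in Corollary \ref{cor-1-3}(i) is not $o(k^{(d-1)/2})$ at any such $\tau$. For $d=2$ the same is true for $B=0$ on $S^2$.

On $S^2$ let $y\in[-1,1]$ be the height and $\varphi$ the longitude. For the potential $a(y)\,d\varphi$ the operator $\nabla^*\nabla$ acts on the functions $e^{il\varphi}v(y)$ as
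\[
\mathbf a_l=-\partial_y(1-y^2)\partial_y+\frac{(l-ka(y))^2}{1-y^2}.
\]
A constant field $b$ corresponds to $a=by$. Suppose that $\mathsf k=kb$ is an integer and $|l|\le\mathsf k$. Then the eigenfunctions of $k^{-1}\mathbf a_l$ are
\[
(1-y)^{(\mathsf k-l)/2}(1+y)^{(\mathsf k+l)/2}P_n^{(\mathsf k-l,\mathsf k+l)}(y),
\]
where $P_n$ are the Jacobi polynomials. The eigenvalues are
\begin{equation}
(2n+1)b+n(n+1)/k,\qquad n=0,1,\dots
\label{A-1}
\end{equation}
They form the well-known spectrum of the monopole, with multiplicities $2\mathsf k+2n+1$. In particular, at $\tau=3b$ the remainder has the same magnitude as the principal part. So an exceptional set is necessary.

\subsection{A smooth counterexample}

\begin{proof}[Proof of Theorem \ref{thm-1-4}]
Take $\chi\in C_0^\infty(1,2)$ equal to $1$ on $[\frac54,\frac74]$, and put
\[
a(y)=\sum_{j\ge2}b_j\,y\,\chi(2^jy),\qquad b_j=2^{-j^2}.
\]
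Then $a(y)\,d\varphi$ is a smooth $1$-form on $S^2$.

Fix $\tau>0$ and a large $j$, and write $b=b_j$. Choose $n\asymp b^{-1}$ with $b\le\tau-(2n+1)b\le3b$. Let $k=k_j\asymp b^{-3}$ be the multiple of $b^{-1}$ nearest to $n(n+1)/(\tau-(2n+1)b)$. Then (\ref{A-1}) equals $\tau+O(k^{-1})$.

There are $\asymp2^{-j}k^{2/3}$ integers $l$ with $|2^jl/(kb)-\frac32|\le\frac1{16}$. For each of them let $v$ be the normalized $n$-th eigenfunction for the constant field $b$. Its quadratic form gives
\[
\int(1-y^2)|v'|^2dy\le Ck,\qquad\int\Bigl(y-\frac l{kb}\Bigr)^2|v|^2dy\le\frac C{kb^2}\le C'b.
\]
Multiply $v$ by $\chi_2(2^jy)$, where $\chi_2\in C_0^\infty(\frac54,\frac74)$ equals $1$ on $[\frac{11}8,\frac{13}8]$. Since $4^jb\to0$, the product has norm at least $\frac12$. On its support $a=by$. So it is a quasimode of $k^{-1}\mathbf a_l-\tau$ with error $O(2^jk^{-1/2})$. Different $l$ correspond to orthogonal invariant subspaces. Hence for $k=k_j$
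\begin{equation}
N_k(\tau+C2^jk^{-1/2})-N_k(\tau-C2^jk^{-1/2})\ge c\,2^{-j}k^{2/3}.
\label{A-2}
\end{equation}
Note that $2^j=k_j^{o(1)}$.

Let $\frac12<\theta<\frac23$. Suppose that $|N_k-k\cN|\le Ck^\theta$ for all $k$ on a set $S\subset(0,\infty)$ of positive measure. Choose a density point $\tau$ of $S$ at which the monotone function $\cN$ is differentiable. For large $k$ there are $\tau_\pm\in S$ with $k^{\theta-1}\le\pm(\tau_\pm-\tau)\le2k^{\theta-1}$. Then $N_k(\tau_+)-N_k(\tau_-)=O(k^\theta)$, which contradicts (\ref{A-2}). It remains to take a countable union over $C$ and $\theta$.
\end{proof}

\end{document}
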